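\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\U{{\rm U}}
\def\Gal{{\rm Gal}}
\def\Hom{{\rm Hom}}
\def\Sel{{\rm Sel}}
\def\Sym{{\rm Sym}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\F{\mathbb{F}}
\def\CO{\mathcal{O}}
\def\CX{\mathcal{X}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exam}[equation]{Example}

\begin{document}

\begin{abstract}
Let $\Pi$ be a cohomological polarizable cuspidal representation of $\GL_{2r}$ over a totally real or CM field, for which $1/2$ and $3/2$ are critical. We prove that $L(1/2,\Pi\otimes\chi)\neq 0$ for $100\%$ of the characters $\chi$ of order $p$ and conductor prime to $p$, under explicit hypotheses. The main ones are that $\Pi$ is ordinary at $p$ and that its residual Galois representation is absolutely irreducible and not self-dual. There is no bound on $r$, and symmetric powers of modular forms give examples in every even degree. The proof combines Smith's theorem on Selmer groups in twist families with Wan's theorem on Eisenstein congruences for unitary groups. \\
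R\'esum\'e: Soit $\Pi$ une repr\'esentation cuspidale cohomologique et polarisable de $\GL_{2r}$, ordinaire en $p$. Sous des hypoth\`eses explicites, nous montrons que $L(1/2,\Pi\otimes\chi)\neq0$ pour $100\%$ des caract\`eres $\chi$ d'ordre $p$ et de conducteur premier \`a $p$, quel que soit $r$.
\end{abstract}

\title[Non-vanishing of twists of prime order]{Selmer groups and non-vanishing of almost all twists of prime order for $\GL_{2r}$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{The general setting}

Let $F$ be a number field with absolute Galois group $G_F$, and let $p$ be an odd prime which splits completely in $F$. Fix an isomorphism $\bar\Q_p\simeq\C$. We identify Hecke characters of finite order with characters of $G_F$, letting uniformizers correspond to geometric Frobenius elements. The cyclotomic character is denoted $\epsilon$, and its Hodge--Tate weight is $1$.

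Let $\CX_p(H)$ be the set of characters of $G_F$ of order $p$ which are unramified above $p$ and whose conductor has norm at most $H$. We say that a property holds for {\it almost all $\chi\in\CX_p$} if there is a $c>0$ such that, for all large $H$,
\begin{equation}
\label{eqn:almost}
\#\{\chi\in\CX_p(H) \ : \ \text{the property fails for }\chi\}\ \leq\ \exp\left(-c\sqrt{\log\log\log H}\right)\cdot\#\CX_p(H).
\end{equation}
If each of finitely many properties holds for almost all $\chi$, then so does their conjunction.

Let $V$ be a continuous representation of $G_F$ of dimension $2r$ over $\Q_p$, unramified outside a finite set of places. Its semisimplified reduction is denoted $\bar V$.

\begin{defn}
We call $V$ {\it balanced} if the following conditions hold.
\begin{itemize}
\item[(B1)] For $v\mid p$ there is an exact sequence $0\to V_v^+\to V\to V_v^-\to0$ of $G_{F_v}$-modules with $\dim V_v^\pm=r$. Here $V_v^+$ (resp., $V_v^-$) is a successive extension of unramified twists of characters $\epsilon^m$ with $m\geq2$ (resp., $m\leq-1$).
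\item[(B2)] For finite $v\nmid p$, no open subgroup of $G_{F_v}$ fixes a nonzero vector of $V$ or of $V^*(1)$.
\item[(B3)] Complex conjugation at each real place has trace $0$ on $V$.
\end{itemize}
We call $V$ {\it generic} if $\bar V$ is absolutely irreducible and $\bar V\not\simeq\bar V^*(1)$.
\end{defn}

Suppose that $V$ is balanced. Let $\chi$ be a character of finite order of $G_F$, or of a decomposition group, with values in a finite extension $E$ of $\Q_p$. Write $V_\chi=V\otimes_{\Q_p}E(\chi)$, and define $V^\pm_{v,\chi}$ in the same way.

\begin{lemma}
\label{lem:local}
If $v\nmid p$ is finite, then $H^i(F_v,V_\chi)=0$ for all $i$. If $v\mid p$, then $H^0(F_v,V_\chi)=0$, the sequence
$$
0\longrightarrow H^1(F_v,V^+_{v,\chi})\longrightarrow H^1(F_v,V_\chi)\longrightarrow H^1(F_v,V^-_{v,\chi})
$$
is exact, and $\dim_E H^1(F_v,V^+_{v,\chi})=r$.
\end{lemma}

\begin{proof}
For $v\nmid p$, condition (B2) and local duality give $H^0=H^2=0$, and the local Euler characteristic is $0$. Now let $v\mid p$. By (B1), no constituent of $V_\chi$ is trivial or cyclotomic. Hence $H^0$ and $H^2$ vanish for $V_\chi$ and for $V^\pm_{v,\chi}$, and the sequence is exact. Since $F_v=\Q_p$, the Euler characteristic formula gives the dimension.
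\end{proof}

Let $S$ be a finite set of places containing those above $p\infty$ and those where $V_\chi$ ramifies. The Selmer group of $V_\chi$ is
$$
\Sel(F,V_\chi)=\ker\Big(H^1(G_{F,S},V_\chi)\longrightarrow\bigoplus_{v\mid p}H^1(F_v,V^-_{v,\chi})\Big).
$$
By Lemma~\ref{lem:local} its elements are locally trivial away from $p$, and it does not depend on $S$.

\section{The case of $\GL_{2r}$ and the definition of admissible primes}

From now on $F$ is totally real or CM. Its maximal totally real subfield is $F^+$, and a superscript $c$ denotes complex conjugation, which acts trivially if $F=F^+$. Let $\Pi$ be a unitary cuspidal automorphic representation of $\GL_{2r}(\A_F)$. We make two assumptions. The first is that
\begin{equation}
\label{eqn:polarized}
\Pi^c\simeq\Pi^\vee\otimes(\eta\circ N_{F/F^+})
\end{equation}
for a Hecke character $\eta$ of $F^+$ which has finite order and is trivial at the infinite places. The second is that at every infinite place the Langlands parameter of $\Pi$ restricts to $\C^\times$ as $\bigoplus_i(z/\bar z)^{a_i}$, where the $a_i\in\frac12+\Z$ may depend on the place and satisfy
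\begin{equation}
\label{eqn:gap}
a_1>\dots>a_r\geq\tfrac32,\qquad -\tfrac32\geq a_{r+1}>\dots>a_{2r}.
\end{equation}
Thus $\Pi$ is regular algebraic, and the successive points $1/2$ and $3/2$ are both critical for $L(s,\Pi)$.

There is a semisimple representation $V_\Pi$ of $G_F$ over $\bar\Q_p$ with
$$
L(V_\Pi,s)=L(s+\tfrac12,\Pi).
$$
Its Hodge--Tate weights have the form $a_i+\frac12$, with the $a_i$ as in (\ref{eqn:gap}). At each finite $v\nmid p$ its Weil--Deligne representation is pure of weight $-1$. If $v\mid p$ and $\Pi_v$ is unramified, then $V_\Pi$ is crystalline at $v$, and the Frobenius eigenvalues are the Satake parameters of $\Pi_v\otimes|\ |^{1/2}$. (See \cite[Theorem 2.1.1]{blggt}, which collects the work of many authors, and Caraiani~\cite{caraiani} for purity.)

\begin{defn}
The prime $p$ is {\it admissible} for $\Pi$ if the following conditions hold.
\begin{itemize}
\item[(A1)] We have $p\geq2r+3$, the prime $p$ splits completely in $F$, and $\Pi$ is unramified above $p$. Moreover $V_\Pi$ has a model $V$ over $\Q_p$.
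\item[(A2)] For $v\mid p$, the restriction of $V$ to $G_{F_v}$ is ordinary. That is, it is upper triangular with diagonal characters $\mu_i\epsilon^{m_i}$, where the $\mu_i$ are unramified and $m_1>\dots>m_{2r}$.
\item[(A3)] The representation $V$ is generic.
\end{itemize}
\end{defn}

\begin{lemma}
\label{lem:balanced}
If $p$ is admissible for $\Pi$, then $V$ is balanced.
\end{lemma}

\begin{proof}
The $m_i$ are the Hodge--Tate weights, so (\ref{eqn:gap}) gives $m_r\geq2$ and $m_{r+1}\leq-1$. The $r$-th step of the flag in (A2) therefore satisfies (B1).

Let $v\nmid p$ be finite. Both $V$ and $V^*(1)$ are pure of weight $-1$ over every finite extension of $F_v$. An invariant vector lies in the kernel of the monodromy operator, where all Frobenius weights are at most $-1$. It must therefore be zero, which is (B2).

If $F$ has a real place then $F=F^+$, and (\ref{eqn:polarized}) gives $V_\Pi\simeq V_\Pi^*(1)\otimes\eta$. On a complex conjugation, $\epsilon$ takes the value $-1$ and $\eta$ takes the value $1$. So its trace on $V$ equals its own negative, which is (B3).
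\end{proof}

\section{The case $\Pi=\Sym^n\pi_f\otimes\chi_0$ with $n$ odd}

Let $f=\sum a_m(f)q^m$ be a newform without complex multiplication, of even weight $k\geq4$ and level $N_f$. Let $\pi_f$ be the associated unitary representation of $\GL_2(\A_\Q)$, with central character $\omega_f$. Let $n=2r-1$, and let $\chi_0$ be a Dirichlet character. By Newton--Thorne~\cite{newton-thorne},
$$
\Pi=\Sym^n\pi_f\otimes\chi_0
$$
is a cuspidal representation of $\GL_{2r}(\A_\Q)$. It satisfies (\ref{eqn:polarized}) with the even character $\eta=\omega_f^n\chi_0^2$. Its exponents at infinity are $\pm j(k-1)/2$ for $j=1,3,\dots,n$, so it also satisfies (\ref{eqn:gap}). We write $\rho_f$ for the $p$-adic representation with $L(\rho_f,s)=L(f,s)$.

\begin{lemma}
\label{lem:sym}
Assume that $\omega_f^n\chi_0^2\neq1$. Let $p\geq n+4$ be a prime dividing neither $N_f$ nor the conductor of $\chi_0$. Suppose that the coefficients of $f$ and the values of $\chi_0$ lie in $\Z_p$, that $a_p(f)\in\Z_p^\times$, and that the image of $\bar\rho_f$ contains $\SL_2(\F_p)$. Then $p$ is admissible for $\Pi$.
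\end{lemma}

\begin{proof}
Being odd, $\rho_f$ is defined over its field of traces $\Q_p$. We take $V=\Sym^n\rho_f\otimes\chi_0\,\epsilon^{(n(k-1)+1)/2}$, and (A1) holds. Since $a_p(f)$ is a unit, $\rho_f$ is ordinary at $p$ (see Wiles~\cite{wiles}), and (A2) follows.

The group $\SL_2(\F_p)$ is perfect, so it is the image under $\bar\rho_f$ of the commutator subgroup $D$ of $G_\Q$. As $n<p$, the group $D$ acts absolutely irreducibly on $\bar V$. We have $\bar V^*(1)\simeq\bar V\otimes\bar\eta^{-1}$. An isomorphism $\bar V\to\bar V\otimes\bar\eta^{-1}$ commutes with $D$, so it is a scalar, and this forces $\bar\eta=1$. But $\eta$ is nontrivial with values in the roots of unity of $\Z_p$, on which reduction is injective. This proves (A3).
\end{proof}

If $f$ has nontrivial quadratic nebentypus, then we may take $\chi_0=1$ for every odd $n$. If the nebentypus is trivial, then any non-real $\chi_0$ is allowed.

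\begin{exam}
\label{exam:delta}
Let $f=\Delta$, and let $\chi_0$ be a cubic character of conductor $7$. By Swinnerton-Dyer~\cite{swinnerton-dyer}, the image of $\bar\rho_\Delta$ contains $\SL_2(\F_p)$ unless $p\in\{2,3,5,7,23,691\}$. By Lygeros--Rozier~\cite{lygeros-rozier}, the only primes $p<10^{10}$ dividing $\tau(p)$ are $2,3,5,7,2411$ and $7758337633$. Hence every other prime $p\equiv1\pmod3$ with $n+4\leq p<10^{10}$ is admissible. For instance, $p=13$ is admissible for all odd $n\leq9$, and $p=10^9+9$ is admissible for all odd $n<10^9$.
\end{exam}

\begin{exam}
\label{exam:hida}
There are examples for every odd $n$. Fix a non-real $\chi_0$ and an elliptic curve $A/\Q$ of conductor $N_A$ without complex multiplication. By Serre~\cite{serre72,serre81}, there are arbitrarily large primes $p$, congruent to $1$ modulo the order of $\chi_0$, such that $a_p(A)\notin\{0,\pm1\}$ and $G_\Q$ surjects onto $\GL(A[p])$.

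Take such a $p$ large enough. Then $a_p(A)\not\equiv0,\pm1\pmod p$, and no other eigenform of weight $2$ and level $N_A$ is congruent to the form attached to $A$. Since $U_p=\pm1$ on $p$-new forms of weight $2$, the ordinary stabilization of this form defines a component of rank one in $S_2(\Gamma_0(N_Ap),\Z_p)$. By Hida's control theorem~\cite{hida}, the corresponding component in weight $p+1$ also has rank one. It is $p$-old, being ordinary of weight greater than $2$. We obtain a newform $f$ of weight $p+1$, trivial nebentypus and level dividing $N_A$, and it satisfies the hypotheses of Lemma~\ref{lem:sym}.
\end{exam}

\section{The main result on central $L$-values}

One expects the central value of a cuspidal $L$-function to be nonzero for $100\%$ of its twists by characters of a fixed odd prime order. For elliptic curves this is part of the conjectures of David--Fearnley--Kisilevsky~\cite{dfk}. We prove it in arbitrary even degree for admissible primes and conductors prime to $p$.

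\begin{thm}
\label{thm:main}
Let $F$ be totally real or CM. Let $\Pi$ be a unitary cuspidal automorphic representation of $\GL_{2r}(\A_F)$ satisfying {\rm(\ref{eqn:polarized})} and {\rm(\ref{eqn:gap})}, and let $p$ be admissible for $\Pi$. Then, for almost all $\chi\in\CX_p$ in the sense of {\rm(\ref{eqn:almost})},
$$
L(\tfrac12,\Pi\otimes\chi)\neq0\qquad\text{and}\qquad\Sel(F,V_\chi)=0.
$$
\end{thm}

No assumption is made on the order of vanishing of $L(s,\Pi)$ itself. Lemma~\ref{lem:sym} and Example~\ref{exam:hida} give the following consequence.

\begin{cor}
Let $f,n,\chi_0$ and $p$ be as in Lemma~\ref{lem:sym}. Then
$$
L\Big(\Sym^nf\otimes\chi_0\chi,\ \tfrac{n(k-1)+1}{2}\Big)\neq0
$$
for almost all Dirichlet characters $\chi$ of order $p$ and conductor prime to $p$. In particular, for every $r\geq1$ there are a cuspidal representation of $\GL_{2r}(\A_\Q)$ and a prime $p$ such that almost all of these twists have nonzero central value.
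\end{cor}

\begin{cor}
Let $\Pi_1,\dots,\Pi_t$ be as in Theorem~\ref{thm:main}, of arbitrary even degrees, and let $p$ be admissible for all of them. Let $F_\chi/F$ be the cyclic extension cut out by $\chi$. Then, for almost all $\chi\in\CX_p$, the base changes to $F_\chi$ satisfy
$$
{\rm ord}_{s=1/2}\,L(s,\Pi_{i,F_\chi})={\rm ord}_{s=1/2}\,L(s,\Pi_i)\qquad(1\leq i\leq t).
$$
\end{cor}

Indeed, $L(s,\Pi_{i,F_\chi})=\prod_{j=0}^{p-1}L(s,\Pi_i\otimes\chi^j)$, and $\chi\mapsto\chi^j$ permutes $\CX_p(H)$ for $0<j<p$.

\begin{rem}
For a general cuspidal representation of $\GL_m$, character twists with nonzero central value were obtained by Rohrlich~\cite{rohrlich} for $m=2$, and over $\Q$ by Luo~\cite{luo} for $m=3$ and by Radziwi\l\l--Yang~\cite{radziwill-yang} for $m=4$.

In higher degree, the closest result is that of Dimitrov--Januszewski--Raghuram~\cite{djr}. They treat representations of symplectic type over totally real fields, under a condition like (\ref{eqn:gap}) and a weaker form of ordinarity, and they need no residual hypothesis. Their characters have $p$-power conductor, so only finitely many have any given order. See also Eischen~\cite{eischen} for unitary groups.

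For characters of fixed order, Kriz--Nordentoft~\cite{kriz-nordentoft} obtain lower bounds of the shape $H/(\log H)^{1-\alpha}$ for the number of non-vanishing twists of a newform; see also \cite{fischer-nordentoft}. Moment methods give positive proportions in certain families of Hecke $L$-functions; see \cite{cdd} and the references there. We know of no earlier result giving a positive proportion of non-vanishing among the twists of fixed order of a cuspidal representation of $\GL_m$ over a number field with $m>4$.
\end{rem}

\begin{rem}
Theorem~\ref{thm:main} does not prove the expectation in full. Condition (\ref{eqn:gap}) excludes symmetric powers of elliptic curves. Condition (A3) excludes self-dual $\Pi$, which is why $\chi_0$ appears in Example~\ref{exam:delta}. Nothing is claimed for non-admissible primes.

The two deep inputs are due to Smith~\cite{smith1,smith2} and Wan~\cite{wan}, and they are stated below in the form in which we use them. Wan's paper is cited in its arXiv version. Both it and Proposition~\ref{prop:converse} rely on the endoscopic classification for unitary groups. The plan of combining Smith's statistics with a converse theorem is familiar from Goldfeld's conjecture for quadratic twists of elliptic curves; see, for example, Burungale--Tian~\cite{burungale-tian}.
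\end{rem}

\section{Selmer groups and proof of Theorem~\ref{thm:main}}

We begin with Smith's theorem. Let $\xi$ be a primitive $p$-th root of unity, and put $\CO=\Z_p[\xi]$ and $\varpi=\xi-1$, so that $\CO/\varpi=\F_p$. Let $N$ be a discrete $G_F$-module which is cofree of finite corank over $\CO$. Let $S$ be a finite set of places containing those above $p\infty$ and those where $N$ ramifies. For a character $\chi$ with values in $\langle\xi\rangle$, the twist $N^\chi$ satisfies $N^\chi[\varpi]=N[\varpi]$.

For each $v\in S$, fix a character $\chi_v:G_{F_v}\to\langle\xi\rangle$ and a divisible submodule $W_v\subset H^1(F_v,N^{\chi_v})$. Let $W_{v,1}$ be the preimage of $W_v$ in $H^1(F_v,N[\varpi])$, and put
\begin{equation}
\label{eqn:index}
u=\sum_{v\in S}\Big(\dim_{\F_p}W_{v,1}-\dim_{\F_p}H^0(F_v,N[\varpi])\Big).
\end{equation}
Consider the characters $\chi:G_F\to\langle\xi\rangle$ which restrict to $\chi_v$ for all $v\in S$. The {\it height} of $\chi$ is the norm of the product of its ramified primes outside $S$. Smith defines a subgroup $\Sel\,N^\chi\subset H^1(F,N^\chi)$ by the conditions $W_v$ at $v\in S$ and by standard local conditions elsewhere; see \cite[Notation 2.1]{smith2}. We will need only that locally trivial classes satisfy the latter conditions.

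\begin{thm}[Smith]
\label{thm:smith}
Assume the following.
\begin{itemize}
\item[(a)] The module $N[\varpi]$ is absolutely irreducible, has dimension at least $2$, and is not isomorphic to its Cartier dual $\Hom(N[\varpi],\mu_p)$.
\item[(b)] If $M$ is $N[\varpi]$ or its Cartier dual, then no nonzero class in $H^1(F,M)$ vanishes on every procyclic subgroup of $G_{F(\mu_p)}$.
\item[(c)] We have $u=0$.
\end{itemize}
Then there is a $c>0$ such that, for all large $H$, the proportion of $\chi$ of height at most $H$ for which $\Sel\,N^\chi$ contains a nonzero divisible $\CO$-module is at most $\exp(-c\sqrt{\log\log\log H})$.
\end{thm}

\begin{proof}
We derive this from \cite[Theorem 2.14]{smith2}, using the terminology of that paper. By (a), the only submodules of $N[\varpi]$ are $0$ and $N[\varpi]$, and $N/N[\varpi]\simeq N$. So all Tamagawa ratios equal $1$, every twist is favored, and $N$ is uncofavored. Again by (a), $N$ lacks self-dual structure and every automorphism of $N[\varpi]$ is a scalar. By (b), neither $N$ nor its dual has a nonzero universal Selmer element. Thus $N$ is in the non-self-dual case \cite[Case 2.12]{smith2}.

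Since $H^0(F,N[\varpi])=0$, Smith's Selmer ranks are
$$
r_j(\chi)=\dim_{\F_p}\varpi^{j-1}\big((\Sel\,N^\chi)[\varpi^j]\big),\qquad j\geq1.
$$
His theorem compares the distribution of the nonincreasing sequence $(r_j(\chi))_j$, for $\chi$ of height at most $H$, with the probabilities
$$
P(r_1\,|\,\infty)\prod_{j\geq1}P(r_{j+1}\,|\,r_j).
$$
Here, because $u=0$, the number $P(a\,|\,b)$ is the probability that a random $b\times b$ matrix over $\F_p$ has kernel of dimension $a$, and $P(a\,|\,\infty)$ is its limit as $b\to\infty$. The theorem says that the sum over all sequences of the absolute differences is at most $\exp(-c\sqrt{\log\log\log H})$.

If $\Sel\,N^\chi$ contains a nonzero divisible $\CO$-module, then $r_j(\chi)$ is eventually equal to a constant $b\geq1$. Since $P(b\,|\,b)=p^{-b^2}<1$, the product above is $0$ for every such sequence. The bound follows.
\end{proof}

\begin{prop}
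\label{prop:selmer}
Let $V$ be balanced and generic of dimension $2r\leq p-3$. Then $\Sel(F,V_\chi)=0$ for almost all $\chi\in\CX_p$.
\end{prop}

\begin{proof}
Choose a stable lattice $T\subset V$, and put $N=(V/T)\otimes_{\Z_p}\CO$ and $E=\Q_p(\xi)$. Then $N[\varpi]\simeq\bar V$, and $N^\chi$ is the quotient of $V_\chi$ by a lattice. Fix $S$ and the local characters $\chi_v$. For $v\mid p$, let $W_v$ be the image of $H^1(F_v,V^+_{v,\chi_v})$ in $H^1(F_v,N^{\chi_v})$. By Lemma~\ref{lem:local} it is divisible of corank $r$ over $\CO$. For the other $v\in S$, let $W_v=0$. We check the hypotheses of Theorem~\ref{thm:smith}. Hypothesis (a) holds because $V$ is generic.

For (b), let $M$ be $\bar V$ or $\bar V^*(1)$. Let $\Gamma$ be the image of $G_F$ in $\GL(M)$, and let $L$ be the field cut out by $M$ and $\mu_p$. Suppose that a class vanishes on every procyclic subgroup of $G_{F(\mu_p)}$. Its restriction to $G_L$ is a homomorphism which kills every element, so the class comes from $H^1(\Gal(L/F),M)$. The kernel of $\Gal(L/F)\to\Gamma$ embeds in $\F_p^\times$, so this group equals $H^1(\Gamma,M)$. As $M$ is faithful and irreducible, $\Gamma$ has no nontrivial normal $p$-subgroup. For such a group, Guralnick~\cite[Theorem A]{guralnick} shows that $H^1$ vanishes on every faithful module of dimension at most $p-3$. This proves (b).

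For (c), multiplication by $\varpi$ on $N^{\chi_v}$ gives an exact sequence
$$
0\longrightarrow H^0(F_v,N^{\chi_v})/\varpi\longrightarrow W_{v,1}\longrightarrow W_v[\varpi]\longrightarrow0.
$$
We also have $H^0(F_v,N[\varpi])=H^0(F_v,N^{\chi_v})[\varpi]$. For a cofinitely generated $\CO$-module $B$, the difference $\dim B[\varpi]-\dim B/\varpi$ is the corank of $B$. Hence the term of (\ref{eqn:index}) at $v$ is
$$
{\rm corank}_\CO\,W_v-\dim_EH^0(F_v,V_{\chi_v}).
$$
By Lemma~\ref{lem:local}, this is $r$ for $v\mid p$ and $0$ for finite $v\nmid p$. At a complex place it is $-2r$. At a real place $\chi_v$ is trivial, since $p$ is odd, and the term is $-r$ by (B3). There are $[F:\Q]$ places above $p$, so $u=r[F:\Q]-r[F:\Q]=0$.

Now suppose that $\Sel(F,V_\chi)\neq0$. The kernel of $\Sel(F,V_\chi)\to H^1(F,N^\chi)$ is finitely generated over $\Z_p$, so the image is a nonzero divisible $\CO$-module. By Lemma~\ref{lem:local}, its elements are locally trivial away from $p$ and lie in $W_v$ for $v\mid p$. The image is therefore contained in $\Sel\,N^\chi$, and Theorem~\ref{thm:smith} bounds the proportion of such $\chi$.

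Finally, there are only finitely many tuples $(\chi_v)_{v\in S}$. A character of order $p$ is tamely ramified outside $S$, so for each tuple the norm of the conductor of $\chi$ is a constant multiple of its height. Summing over the tuples which are unramified above $p$, and decreasing $c$, we obtain (\ref{eqn:almost}).
\end{proof}

We pass from Selmer groups to $L$-values by Eisenstein series on $\U(r+1,r+1)$, induced from the maximal parabolic subgroup with Levi factor $\GL_1\times\U(r,r)$. The central value occurs in the constant term, and its vanishing leads to congruences with cusp forms and then to Selmer classes. For conjugate self-dual representations over imaginary quadratic fields, this was carried out by Skinner--Urban~\cite{skinner-urban}. Our twists are in general not conjugate self-dual, and we need the following case of \cite[Theorem 1.3]{wan}. The hypothesis (QS) of that theorem holds automatically for a quasi-split group.

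\begin{thm}[Wan]
\label{thm:wan}
Let $K$ be a CM field in which the odd prime $p$ splits completely. Let $\pi$ be a cuspidal representation of the quasi-split group $\U(r,r)$ attached to $K/K^+$, with holomorphic discrete series at infinity and cuspidal base change $\Sigma$. Assume that $\pi$ is unramified and ordinary above $p$. Let $\tau$ be a Hecke character of $K$ of finite order, unramified above $p$, and put $M=V_\Sigma\otimes\tau$. Assume that $\bar M$ is absolutely irreducible and that neither $0$ nor $1$ is a Hodge--Tate weight of $M$. If $L(M^*(1),0)=0$, then the $p^\infty$-Selmer group of $M$ has positive corank.
\end{thm}

Write $B$ for the quotient of $M$ by a stable lattice. The Selmer group in this theorem is the one defined in \cite[Section 2]{wan}. It is contained in the kernel of
$$
H^1(G_{K,S},B)\longrightarrow\bigoplus_{w\mid p}H^1(K_w,B_w^-),
$$
where $B_w^-$ is the quotient of $B$ by the $r$-th step of the ordinary flag. The corank of this kernel is $\dim\Sel(K,M)$. So the conclusion of the theorem implies $\Sel(K,M)\neq0$.

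Let $\Pi$ and $p$ be as in Theorem~\ref{thm:main}. We choose a CM field $K\supset F$ with $K^+=F^+$. If $F$ is CM, put $K=F$. If $F$ is totally real, choose a prime $q\equiv3\pmod4$ such that $-q$ is a nonzero square modulo $p$ and both $F$ and $\Pi$ are unramified above $q$. Put $K=F(\sqrt{-q})$, and let $\delta$ be the quadratic character of $K/F$. Then $\delta$ is ramified above $q$, whereas $\bar V$ and $\Pi$ are not. So restriction to $G_K$ does not change the image of $\bar V$, and $\Pi\not\simeq\Pi\otimes\delta$. In both cases, therefore, $p$ splits completely in $K$, the restriction $\bar V|_{G_K}$ is absolutely irreducible, and the base change $\Pi_K$ is cuspidal (see Arthur--Clozel~\cite{arthur-clozel}).

\begin{prop}
\label{prop:converse}
Let $\chi$ be a Hecke character of $F$ of finite order, unramified above $p$. If $\Sel(K,V_\chi)=0$, then $L(\frac12,\Pi\otimes\chi)\neq0$.
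\end{prop}

\begin{proof}
We first extend $\eta$ to a Hecke character $\psi$ of $K$ which has finite order and is unramified above $p$. By (\ref{eqn:polarized}) and (A1), $\eta$ is unramified above $p$. Choose a $c$-stable open compact subgroup $U\subset\A_{K,f}^\times$ which contains the local units above $p$. Take it so small at the other places that it contains no nontrivial root of unity of $K$, and that $\eta$ is trivial on $U\cap\A_{F^+,f}^\times$.

Suppose that $a\in\A_{F^+}^\times$ can be written as $\alpha yz$, with $\alpha\in K^\times$, $y\in U$ and $z\in K_\infty^\times$. Then $\alpha^c/\alpha$ lies in $U$ and has absolute value $1$ at every infinite place. It is thus a root of unity, and so equals $1$. Hence $\alpha$, $y$ and $z$ are all fixed by $c$, and $\eta(a)=1$. It follows that $\eta$ defines a character of the image of $\A_{F^+}^\times$ in the finite group $\A_K^\times/K^\times UK_\infty^\times$. Let $\psi$ be any extension of it to the whole group. Then $\psi\psi^c=\eta\circ N_{K/F^+}$, so
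$$
\Sigma=\Pi_K\otimes\psi^{-1}
$$
is cuspidal and satisfies $\Sigma^c\simeq\Sigma^\vee$.

Next we descend $\Sigma$ to the quasi-split group $\U(r,r)$, following Mok~\cite{mok}. The representation $\Sigma$ is either conjugate-orthogonal or conjugate-symplectic, and its local parameters have the same parity \cite[Theorems 2.4.2 and 2.4.10]{mok}. At an infinite place the parameter is a sum of distinct characters $(z/\bar z)^a$ with $a\in\frac12+\Z$. Such a sum is conjugate-symplectic and not conjugate-orthogonal. Hence $\Sigma$ is a simple generic parameter for $\U(r,r)$ with respect to the standard base change.

The global component group of this parameter is trivial, so every member of its packet occurs in the discrete spectrum \cite[Theorem 2.5.2]{mok}. The packets at infinity are discrete series packets, and we choose a member $\pi$ which is holomorphic at every infinite place. Being tempered at infinity, $\pi$ is cuspidal by Wallach~\cite{wallach}.

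Above $p$ the group is $\GL_{2r}$, and the components of $\pi$ are components of $\Sigma$. They are therefore unramified. Since $\psi$ is unramified above $p$, the representation $V_\Sigma=V|_{G_K}\otimes\psi^{-1}$ has the shape described in (A2). So the slopes of its crystalline Frobenius are those prescribed by its Hodge--Tate weights. In terms of Satake parameters, this says that $\pi$ is ordinary.

Put $\tau=\psi\cdot\chi_K$, where $\chi_K=\chi\circ N_{K/F}$. After extending scalars, $M=V_\Sigma\otimes\tau$ is $V_\chi|_{G_K}$. Its reduction is absolutely irreducible, and by (B1) neither $0$ nor $1$ is a Hodge--Tate weight. Since $\Sel(K,M)=0$, Theorem~\ref{thm:wan} gives
$$
0\neq L(M^*(1),0)=L\big(\tfrac12,(\Pi_K\otimes\chi_K)^\vee\big)=\overline{L(\tfrac12,\Pi_K\otimes\chi_K)}.
$$
If $K=F$, this is the assertion. Otherwise $L(s,\Pi_K\otimes\chi_K)$ is the product of the entire functions $L(s,\Pi\otimes\chi)$ and $L(s,\Pi\otimes\delta\chi)$, so neither of them vanishes at $s=\frac12$.
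\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:balanced}, (A1) and (A3), Proposition~\ref{prop:selmer} applies to $V$. Hence $\Sel(F,V_\chi)=0$ for almost all $\chi\in\CX_p$. If $F$ is CM, then $K=F$, and Proposition~\ref{prop:converse} gives the non-vanishing.

Suppose that $F$ is totally real. The character $\delta$ is quadratic and is trivial on the decomposition groups above $p$, so $V\otimes\delta$ is also balanced and generic. Shapiro's lemma gives
$$
\Sel(K,V_\chi)=\Sel(F,V_\chi)\oplus\Sel\big(F,(V\otimes\delta)_\chi\big).
$$
By Proposition~\ref{prop:selmer}, both summands vanish for almost all $\chi\in\CX_p$. For these $\chi$, Proposition~\ref{prop:converse} gives $L(\frac12,\Pi\otimes\chi)\neq0$.
\end{proof}

\end{document}
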